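\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bT}{\mathsf{T}}
\newcommand{\bP}{\mathsf{P}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\Sh}{\mathsf{S}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Attr}{\mathrm{Attr}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
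\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Elliptic cohomology, stable envelopes and stable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $q$-Gamma class identifies the torus-equivariant quantum $K$-theory of any smooth semiprojective variety, as a difference module, with its equivariant elliptic cohomology. For a polarized symplectic resolution with isolated fixed points, we recover the difference equations from the elliptic stable envelope and show that their monodromy is the elliptic $R$-matrix. In cohomology we obtain a closed formula for the shift operator of every Hamiltonian cocharacter of every conical symplectic resolution.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Elliptic stable envelopes were introduced by Aganagic and Okounkov \cite{AO} to solve an enumerative problem. The $K$-theoretic counts of quasimaps to a Nakajima variety satisfy $q$-difference equations in the equivariant parameters \cite{Ok17}. It is shown in \cite{AO} that the elliptic stable envelope removes the poles of these counts, and therefore computes the monodromy of the equations. This is why an explicit formula, such as Smirnov's sum over trees for the Hilbert scheme of points in $\C^2$ \cite{Sm}, contains information about curves.

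\subsection{}
The envelopes themselves are now available far beyond quiver varieties \cite{Ok21}. Their relation to curve counting has been established only for GIT quotients \cite{AO,Ok20}, because quasimaps need such a presentation. It is expected to be general. In particular, Kononov and Smirnov propose to extract the quantum difference equations of a variety from elliptic stable envelopes \cite{KS1,KS2,Ko,Sm24}.

For an arbitrary variety the available curve counting theory is the quantum $K$-theory of stable maps, due to Givental and Lee \cite{Gi,Lee}. A description of its difference equations by elliptic cohomology would be the $q$-analog of Iritani's description of the quantum connection by $K$-theory \cite{Ir09}. Such a relation is also anticipated in physics \cite{JM}.

\subsection{}
In this paper we establish this relation. No GIT presentation is used.

Our main result, Theorem \ref{main}, applies to every smooth semiprojective variety $X$ with an action of a torus $\bT$. The variety need not be symplectic, and the fixed points and invariant curves need not be isolated. Let $\J$ be the fundamental solution of quantum $K$-theory at any level, and let $\Gamma$ be the $q$-Gamma class. We prove that $\Gamma\J$ has no poles on $\bT$, and that at \emph{every} point of $\bT$ it maps $K_\bT(X)$ isomorphically onto the corresponding stalk of elliptic cohomology. For noncompact $X$ the stalk is taken with support in an attracting set. The shift operators become the factors of automorphy of a line bundle on $\Ell_\bT(X)$.

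Theorem \ref{mon} concerns polarized conical symplectic resolutions with isolated fixed points. We write $\J$, in a normalized basis, as an explicit convergent series of residues of the elliptic stable envelope. In this basis the shift equation has regular singularities, and its monodromy is the elliptic $R$-matrix. This is the monodromy theorem of \cite{AO} for stable maps and for all such resolutions.

Theorem \ref{prod} is an exact formula in cohomology. It holds for every conical symplectic resolution, with no assumption on polarization or fixed loci. The shift operator of any cocharacter preserving the symplectic form is a finite product of stable envelopes, and their inverses, for the fixed loci of finite cyclic subgroups. Maulik and Okounkov \cite[Chapter 9]{MO} proved this for minuscule cocharacters, where only $X$ itself appears. It is the key step in their computation of quantum cohomology. Shift operators of $T^*(G/P)$ are treated in \cite{BMO,CCCL}.

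\subsection{}
All three theorems come from one construction: shift operators for \emph{rational} cocharacters, which count sections of an $X$-bundle over an orbifold line. A point of $\bT$ determines a rational cocharacter $\sigma$. The shift by $\sigma$ compares $\J$ with a twisted sector of an orbifold $[X/\bmu_k]$, where the fundamental solution has no pole at that point.

Shift operators for integral cocharacters, and their factorization by localization, are known \cite{OP,BMO,MO,Ir17}; for stable maps in $K$-theory see also \cite{QK}. Controlling poles by localization to a subgroup is the method of \cite{AO}. The idea that cyclic fixed loci govern general shifts is due to Kononov and Smirnov, in the setting of quasimaps \cite{KS1,KS2,Ko}. The same loci appear at rational slopes in Floer theory \cite{RZi}.

\subsection{}
Let us state the limits of these results. Theorem \ref{main} is formal in the K\"ahler parameters. Theorem \ref{mon} determines the difference equations up to a change of basis, and does not compute individual $K$-theoretic invariants. We do not prove that the equations are rational in the K\"ahler parameters, and we do not prove a $K$-theoretic version of Theorem \ref{prod}.

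\subsection{}
Section \ref{ellsec} describes the stalks of elliptic cohomology. Section \ref{shiftsec} constructs the rational shift operators. Theorem \ref{main} is stated in Section \ref{mainsec} and proved in Section \ref{proofsec}. The last two sections treat symplectic resolutions, in $K$-theory and in cohomology.

\section{Recollections on equivariant elliptic cohomology}\label{ellsec}

\subsection{}
Let $X$ be a smooth quasi-projective complex variety with an action of a torus $\bT$. We assume that $X$ is \emph{semiprojective}: there is a proper equivariant map
$$\pi:X\to V$$
to a $\bT$-module whose weights lie in an open half-space. Projective varieties and conical symplectic resolutions are examples. The fixed locus $X^\bT$ is projective.

We fix ample equivariant line bundles $L_1,\dots,L_r$, with K\"ahler parameters $z_1,\dots,z_r$. The degree of a curve is the vector $d=(\deg L_i)$. We also fix an algebraic equivariant virtual bundle $\cP$, called the \emph{level}. The choice $\cP=0$ is allowed. For a vector space $M$ put
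$$M\{z\}=\bigcup_{k\geq1} M[[z_1^{1/k},\dots,z_r^{1/k}]][z_1^{-1},\dots,z_r^{-1}].$$

Fix $0<|q|<1$ and a value of $\ln q$. For a rational cocharacter $\sigma$ of $\bT$ we write
$$g_\sigma=\exp(2\pi i\sigma)\in\bT,\qquad X_\sigma=X^{g_\sigma}.$$
Pairing $\sigma$ with the weights of the $L_i$ gives a locally constant function $\mu(\sigma):X^\bT\to\Q^r$.

\subsection{}
We use even topological $K$-theory and even cohomology, with complex coefficients. Every class is recorded by its restriction to $X^\bT$. Through the Chern character, a class in $K_\bT(X)$ becomes a function of $t\in\bT$ with values in $H^{\mathrm{even}}(X^\bT)$. This function is the sum of the roots $v$, each a character of $\bT$ times the exponential of a Chern root. We write $\pair v\sigma$ for the pairing of that character with $\sigma$. By localization, all our operators are matrices acting on $H^{\mathrm{even}}(X^\bT)$.

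Products over roots are extended multiplicatively to virtual bundles. A product over $\alpha<m\leq\beta$ runs over integers $m$. For $\beta<\alpha$ it means the inverse of the product over $\beta<m\leq\alpha$. We use the functions
$$\varphi(x)=\prod_{i\geq0}(1-q^ix),\qquad \theta(x)=\varphi(x)\varphi(q/x),\qquad \theta(qx)=-x^{-1}\theta(x).$$

\subsection{}\label{stalk}
Fix $t_0\in\bT$, and let $\cO_{t_0}$ be the ring of germs of holomorphic functions at $t_0$. Put
$$\Xi=\{\chi\in\mathrm{char}(\bT):\chi(t_0)\in q^\Z\},\qquad \bT_0=\bigcap_{\chi\in\Xi}\ker\chi,\qquad Y=X^{\bT_0}.$$
The stalk at $t_0$ of Grojnowski's elliptic cohomology for the curve $\C^\times/q^\Z$ is $H_\bT(Y)\otimes\cO_{t_0}$, where $H_\bT(pt)$ acts through $\ln(t/t_0)$; see \cite{Gr} and \cite[Section 2.2]{Sm}.

The homomorphism $\Xi\to\Z$ given by $\chi\mapsto\log_q\chi(t_0)$ extends to a rational cocharacter $\sigma$. We call $\sigma$ an \emph{exponent} of $t_0$, and set $u_0=t_0q^{-\sigma}$.

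\begin{Lemma}\label{exp}
The group $\bT_0$ is the Zariski closure of the group generated by $g_\sigma$ and $u_0$. No character satisfies $\chi(u_0)=q^n$ with $n$ a nonzero integer.
\end{Lemma}
\begin{proof}
The equalities $\chi(g_\sigma)=\chi(u_0)=1$ say that $\pair\chi\sigma\in\Z$ and $\chi(t_0)=q^{\pair\chi\sigma}$. This is equivalent to $\chi\in\Xi$.

Suppose that $\chi(u_0)=q^n$, and let $k$ be the order of $g_\sigma$. Then $\chi^k(t_0)\in q^\Z$. Hence $\chi^k(u_0)=1$, and $n=0$.
\end{proof}

For a root $v$ of a bundle on $X$, put $\bar v=v\,q^{-\lfloor\pair v\sigma\rfloor}$. By Lemma \ref{exp}, on each $\bT_0$-isotypic summand of the restriction of the bundle to $Y$ we have
\begin{equation}\label{bar}
\bar v=c\cdot\exp(\text{equivariant Chern root}),
\end{equation}
with a constant $c$ depending only on the summand. Here $c=1$ for the invariant summand, and $c\notin q^\Z$ for the others.

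\subsection{}
Let $\cS=\Theta(\cP)\otimes\mathscr U$ be the line bundle on $\Ell_\bT(X)$ associated with the expression
\begin{equation}\label{thom}
\prod_{v\in\cP}\theta(v)\ \prod_{i=1}^r\frac{\theta(L_i/z_i)}{\theta(L_i)} .
\end{equation}
When $\cP$ is a polarization, this is the bundle used in \cite{AO,Sm}, with $z$ inverted. For any rational cocharacter $\sigma$ define
$$\e_\sigma=z^{\mu(\sigma)}\prod_{v\in\cP}\ \prod_{0<m\leq\pair v\sigma}(-q^m/v).$$
The sections of $\cS$ transform under integral cocharacters $\lambda$ by
\begin{equation}\label{autom}
s(t)=\e_\lambda(t)\,s(tq^{-\lambda}).
\end{equation}

Let $\sigma$ be an exponent of $t_0$. Up to a power of $z$ which is locally constant on $Y$, the expression (\ref{thom}) equals $\e_\sigma$ times the same expression in the barred roots. By (\ref{bar}), the latter is a unit times a local equation of the divisor of (\ref{thom}). So $\e_\sigma$ is a frame of $\cS$ near $t_0$.

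\begin{Definition}
Let $Y^+\subset Y$ be the set of points $y$ for which $\lim_{x\to\infty}x^\sigma y$ exists. We put
$$\cS^+_{t_0}=\e_\sigma\cdot\big(H_\bT(Y,Y\setminus Y^+)\otimes\cO_{t_0}\big)\{z\},$$
where, as always, classes are restricted to $X^\bT$.
\end{Definition}

This is the module of germs of sections of $\cS$ supported on $Y^+$. Two exponents of $t_0$ differ by a rational cocharacter of $\bT_0$, so $Y^+$ does not depend on the choice. For projective $X$ we have $Y^+=Y$.

\section{Shift operators for rational cocharacters}\label{shiftsec}

\subsection{}
We use twisted stable maps of genus zero with two marked points $p_1,p_2$, and their standard obstruction theory \cite{AV,AGV}. In each case below $\cP$ induces a virtual bundle on the source curve $C$. Following \cite{Ok17,RZ}, we twist the virtual structure sheaf by the level:
$$\widehat\cO=(-1)^{\mathrm{rk}\,\mathscr W}\,\cO^\vir\otimes(\det\mathscr W)^{-1},\qquad \mathscr W=R\Gamma(C,\cP)-R\Gamma(p_1,\cP).$$
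The class $\mathscr W$ is additive when the point $p_2$ of one curve is glued to the point $p_1$ of another.

\subsection{}
Let $k$ be the order of $g_\sigma$. Let $M_{\sigma,d}$ be the stack of stable maps $f:(\widetilde C,p_1,p_2)\to X$ of degree $kd$, equipped with a balanced action of $\bmu_k$ on $\widetilde C$ such that

$\bullet$ the points $p_i$ are fixed, and $\zeta\in\bmu_k$ acts on $T_{p_1}\widetilde C$ by $\zeta$;

$\bullet$ $f(\zeta c)=\zeta^{-k\sigma}f(c)$.

\noindent
This is a stack of twisted stable maps from $C=[\widetilde C/\bmu_k]$ to $[X/\bmu_k]$. It has a proper evaluation map to $X_\sigma\times_VX_\sigma$. Let $\LL_i$ be the cotangent line of $\widetilde C$ at $p_i$. Define two operators on the localized $K$-theory of $X_\sigma$:
$$
\J_\sigma=1+\sum_{d\neq0}z^d\,\ev_{1*}\frac{\widehat\cO\otimes\ev_2^*(\cdot)}{1-q^{1/k}\LL_1},\qquad
\J'_\sigma=1+\sum_{d\neq0}z^d\,\ev_{1*}\frac{\widehat\cO\otimes\ev_2^*(\cdot)}{1-q^{-1/k}\LL_2}.
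$$
\emph{The equivariant parameter on $X_\sigma$ is always $tq^{-\sigma}$.} The operator $\J=\J_0$ is the fundamental solution of small quantum $K$-theory \cite{Gi,Lee} at level $\cP$.

\subsection{}
Let $\sigma,\tau$ be rational cocharacters, and let $k,l$ be the orders of $g_\sigma,g_\tau$. Let $\bP$ be the projective line with coordinate $x$ and with orbifold points of orders $k$ and $l$ at $0$ and $\infty$. We define a bundle $X_{\sigma\tau}\to\bP$ by gluing the charts
$$[(\C\times X)/\bmu_k]\ni(x^{1/k},y_0),\qquad [(\C\times X)/\bmu_l]\ni(x^{-1/l},y_\infty)$$
along $\C^\times\times X\ni(x,y)$, where
$$y=x^\sigma y_0=x^\tau y_\infty .$$
The finite groups act so that $x$ and $y$ are invariant. The group $\bT\times\C^\times_q$, after passing to a finite cover, acts by $(x,y)\mapsto(qx,ty)$. On the fibers over $0$ and $\infty$ it acts through $tq^{-\sigma}$ and $tq^{-\tau}$.

Let $\Sec_{\sigma\tau,d}$ be the stack of twisted stable maps to $X_{\sigma\tau}$ which have degree one over $\bP$ and degree $d$ on the bundles induced by the $L_i$. The points $p_1,p_2$ are required to lie over $0,\infty$, in the same twisted sectors as for a section. When $k$ or $l$ equals $1$, this condition is imposed on the virtual class by refined pullback. The evaluation maps take values in $X_\sigma$ and $X_\tau$.

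\begin{Definition}
The \emph{rational shift operator} is
$$\Sh_{\sigma\tau}=\sum_d z^d\,\ev_{1*}\big(\widehat\cO\otimes\ev_2^*(\cdot)\big),$$
where the pushforward from $\Sec_{\sigma\tau,d}$ is defined by localization.
\end{Definition}

The same construction applied to $V$ gives a vector bundle on $\bP$. Its space of sections is
\begin{equation}\label{B}
B_{\sigma\tau}=\bigoplus_\chi\ \bigoplus_{\pair\chi\sigma\leq m\leq\pair\chi\tau}x^mV_\chi ,
\end{equation}
and the summand $x^mV_\chi$ has weight $\chi q^{-m}$. Since $\pi$ is projective, composition with $\pi$ defines a proper map $\Sec_{\sigma\tau,d}\to B_{\sigma\tau}$.

\subsection{}
Define
$$\Gamma_\sigma=\e_\sigma\prod_{v\in TX}\ \prod_{m>\pair v\sigma}(1-q^m/v).$$
In particular, $\Gamma=\Gamma_0=\prod_{v\in TX}\varphi(q/v)$ is the \emph{$q$-Gamma class}.

\begin{Proposition}\label{fact}
$\ \Sh_{\sigma\tau}=\J'_\sigma\,\Gamma_\sigma^{-1}\,\Gamma_\tau\,\J_\tau$.
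\end{Proposition}
\begin{proof}
We apply virtual localization \cite{GP,Qu,KSa} for $\bT\times\C_q^\times$. A fixed map consists of a constant section $y\in Z$, where $Z$ is a component of $X^\bT$, and of $\bT$-fixed bubbles over $0$ and $\infty$. The fixed loci are therefore
$$M_{\sigma,d'}^\bT\times_Z M_{\tau,d''}^\bT,\qquad d=d'+\mu(\tau-\sigma)|_Z+d''.$$
Here $M_{\sigma,0}=X_\sigma$ stands for an absent bubble. The normalization sequence gives
\begin{align*}
T^\vir={}&\big(T^\vir M_{\sigma,d'}+q^{1/k}\LL_2^{-1}\big)+\big(R\Gamma(\bP,TX|_Z)-TX_\sigma\big)\\
&+\big(T^\vir M_{\tau,d''}-TX_\tau+q^{-1/l}\LL_1^{-1}\big).
\end{align*}
The terms with $\LL_i$ smooth the two nodes, and are omitted for absent bubbles. The fixed part is the obstruction theory of the fiber product. The first bracket gives the localization formula for $\J'_\sigma$. The third gives the formula for $\J_\tau$ followed by restriction to $Z$.

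For a root $v$, the monomial $x^m$ is regular at $0$ if $m\geq\pair v\sigma$, and regular at $\infty$ if $m\leq\pair v\tau$. The monomial with $m=\pair v\sigma$, if there is one, accounts for the invariant fiber at $0$. Hence $v$ contributes to the middle bracket the finite sum
\begin{equation}\label{edge}
\sum_{m>\pair v\sigma}vq^{-m}-\sum_{m>\pair v\tau}vq^{-m}.
\end{equation}
Each moving root $v'$ of $T^\vir$ contributes $(1-1/v')^{-1}$. This gives the ratio of the infinite products in $\Gamma_\tau/\Gamma_\sigma$.

Finally, $\mathscr W$ is additive, and on the constant section it is the sum of (\ref{edge}) over the roots of $\cP$. Its contribution, multiplied by $z^{\mu(\tau-\sigma)}$, is $\e_\tau/\e_\sigma$.
\end{proof}

\section{Quantum $K$-theory and elliptic cohomology}\label{mainsec}

\subsection{}
For an integral cocharacter $\lambda$, the shift equation of quantum $K$-theory is
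\begin{equation}\label{qde}
f(tq^{-\lambda})=\mathsf A_\lambda(t)f(t),\qquad \mathsf A_\lambda=\Sh_{\lambda\lambda}^{-1}\Sh_{\lambda0}.
\end{equation}
We have $\J_\lambda(t)=\J(tq^{-\lambda})$ and $\Gamma_\lambda(t)=\e_\lambda(t)\Gamma(tq^{-\lambda})$. By Proposition \ref{fact}, the operator
$$\Psi=\Gamma\,\J$$
satisfies
\begin{equation}\label{inter}
\Psi(t)=\e_\lambda(t)\,\Psi(tq^{-\lambda})\,\mathsf A_\lambda(t).
\end{equation}
Thus $\Psi$ turns (\ref{qde}) into the transformation law (\ref{autom}). This is a statement about meromorphic functions, and it involves only $X^\bT$. The topology of $X$ enters through the behavior of $\Psi$ at the special points of $\bT$.

\begin{Theorem}\label{main}
Let $X$ be any smooth semiprojective $\bT$-variety, and let $\cP$ be any level. Then for every $t_0\in\bT$
$$\boxed{\quad \Psi\Big(\big(K_\bT(X)\otimes\cO_{t_0}\big)\{z\}\Big)=\cS^+_{t_0}\quad}$$
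In particular, all coefficients of the series $\Psi$ are holomorphic on $\bT$. If $X$ is projective, then $\Psi$ is an isomorphism from $K_\bT(X)$, with its shift operators, to the pullback of the elliptic cohomology sheaf $\cS$ under $\bT\to\bT/q^{\mathrm{cochar}(\bT)}$.
\end{Theorem}

The proof is given in Section \ref{proofsec}.

\subsection{}
The K\"ahler parameters are covered as well. The operator $s\mapsto L_i^{-1}s|_{z_i\to qz_i}$ preserves $\cS^+_{t_0}$, because it multiplies the frame $\e_\sigma$ by the invertible class $L_i^{-1}(tq^{-\sigma})$. Under $\Psi$ it corresponds to the $q$-difference operator with matrix
\begin{equation}\label{kahler}
\J^{-1}\,L_i^{-1}\,\J|_{z_i\to qz_i}.
\end{equation}
This is the quantum difference equation of \cite{GT,IMT}.

\vspace{2mm}
\noindent{\bf Example:}
Let $X=\mathbb P^1$, with tangent weights $a^{\pm1}$ at the fixed points $p_\pm$. Take $L_1=\cO(1)$ and $\cP=0$. By \cite{GL}, the components of $\Psi(1)$ are
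$$s_\pm=\frac1{\varphi(q)}\sum_{d\geq0}z^d\,\varphi(q^{d+1})\,\varphi(q^{d+1}a^{\mp1}).$$
At $a=q^m$ a shift of the summation index gives $s_+=z^ms_-$. This is the gluing condition for $\mathscr U$ at the point where the two components of $\Ell_\bT(\mathbb P^1)$ meet.

\vspace{2mm}
\noindent{\bf Example:}
Let $X=\C$, with weight $a$. Then $\Psi=\varphi(q/a)$ has simple zeros at $a=q^m$ for $m>0$. These are exactly the points where $Y=\C$ and $Y^+=\{0\}$.

\section{Proof of Theorem \ref{main}}\label{proofsec}

\subsection{}
Fix $t_0$ and an exponent $\sigma$, and keep the notation of Section \ref{stalk}. Put
$$V^+=\bigoplus_{\chi\in\Xi,\ \pair\chi\sigma\leq0}V_\chi,\qquad V^-=\bigoplus_{\chi\in\Xi,\ \pair\chi\sigma\geq0}V_\chi .$$
Since $\pi$ is proper, $Y^+=Y\cap\pi^{-1}(V^+)$. Consider the modules
$$\cK=\big(K_\bT(X)\otimes\cO_{t_0}\big)\{z\},\qquad 
\cK^+=\big(K_\bT(X_\sigma,\,X_\sigma\setminus\pi^{-1}V^+)\otimes\cO_{u_0}\big)\{z\},$$
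both restricted to $X^\bT$. The two local rings are identified by $u=tq^{-\sigma}$.

\begin{Lemma}\label{frame}
$\ \Gamma_\sigma\cK^+=\cS^+_{t_0}$.
\end{Lemma}
\begin{proof}
By Lemma \ref{exp}, the fixed locus of $u_0$ in $X_\sigma$ is $Y$. The localization theorem at $u_0$ and the equivariant Chern character \cite{Ro} identify $\cK^+$ with $\e_\sigma^{-1}\cS^+_{t_0}$. Next,
$$\Gamma_\sigma=\e_\sigma\prod_{v\in TX}\varphi(q/\bar v).$$
By (\ref{bar}), the product is an equivariant characteristic class on $Y$. It is invertible, because $\varphi(q/c)\neq0$ when $c=1$ or $c\notin q^\Z$.
\end{proof}

\begin{Lemma}\label{reg}
Let $S\subset V$ be a closed invariant subset. The operators $\J_\sigma$ and $\J'_\sigma$ are automorphisms of $\big(K_\bT(X_\sigma,X_\sigma\setminus\pi^{-1}S)\otimes\cO_{u_0}\big)\{z\}$.
\end{Lemma}
\begin{proof}
A power $\LL_i^N$, with $N$ divisible by $k$, descends to the coarse space of $M_{\sigma,d}$. This space has a finite stratification by invariant subvarieties, on each of which $\LL_i^N$ has a nowhere vanishing semi-invariant section. By the excision sequence, a product $\prod_j(\LL_i^N-\chi_j)$, with characters $\chi_j$, annihilates the $K$-theory of equivariant coherent sheaves on $M_{\sigma,d}$.

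Hence $(1-q^{\pm1/k}\LL_i)^{-1}$ acts as a polynomial in $\LL_i$ divided by $\prod_j(1-q^{\pm N/k}\chi_j)$. By Lemma \ref{exp}, this denominator does not vanish at $u_0$. So each coefficient of $\J_\sigma$ or $\J_\sigma'$ is given by a kernel which is regular at $u_0$ and supported on $X_\sigma\times_VX_\sigma$. Such a kernel preserves the module. Both series have the form $1+O(z)$, so their inverses preserve it too.
\end{proof}

\subsection{}
\begin{Proposition}\label{supp}
We have $\ \Sh_{\sigma0}\,\cK\subset\cK^+$, $\ \Sh_{0\sigma}\,\cK^+\subset\cK\ $ and $\ \Sh_{00}\,\cK=\cK$.
\end{Proposition}
\begin{proof}
Let $(\rho,\rho')$ be one of the three pairs, and let $B=B_{\rho\rho'}$. Fix a degree and push $\widehat\cO$ forward along the proper map
$$\Sec_{\rho\rho',d}\to B\times X_\rho\times X_{\rho'}.$$
The resulting kernel $\mathscr F$ is supported on the triples $(s,y,y')$ with $\pi(y)=s(0)$ and $\pi(y')=s(\infty)$.

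Write $B=B^f\oplus B^m$, where $B^f$ is the subspace fixed by $(t_0,q)$. The Koszul class of $B^f\subset B$ is a function which does not vanish at $t_0$. Its product with $\mathscr F$ is supported over $B^f$. Near $t_0$ we may therefore assume that $s\in B^f$ on the support of the kernel. In (\ref{B}), the summand $x^mV_\chi$ lies in $B^f$ if and only if $\chi\in\Xi$ and $m=\pair\chi\sigma$.

For the pair $(\sigma,0)$, the map $s\mapsto s(0)$ is an isomorphism $B^f\to V^+$. The support is thus proper over $X_\sigma$, and its image lies in $\pi^{-1}(V^+)$. This gives the first inclusion.

For the pair $(0,\sigma)$, the map $s\mapsto s(\infty)$ is an isomorphism $B^f\to V^-$. When the kernel is applied to an element of $\cK^+$, we also have $s(\infty)\in V^+$. Only $m=0$ can then occur, so $s$ is constant and $s=\pi(y)=\pi(y')$. The support is proper over $X$, which gives the second inclusion.

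For the pair $(0,0)$ all sections $s$ are constant. So $\Sh_{00}$ preserves $\cK$. It has the form $1+O(z)$ and is therefore invertible on $\cK$.
\end{proof}

\subsection{}
\noindent{\bf Proof of Theorem \ref{main}:}
Proposition \ref{fact} gives
$$\Gamma_\sigma^{-1}\Psi=(\J'_\sigma)^{-1}\,\Sh_{\sigma0},\qquad \Psi^{-1}\Gamma_\sigma=\Sh_{00}^{-1}\,\Sh_{0\sigma}\,\J_\sigma^{-1}.$$
By Lemma \ref{reg} and Proposition \ref{supp}, the first operator maps $\cK$ to $\cK^+$, and the second maps $\cK^+$ to $\cK$. They are inverse to each other. Hence $\Psi\cK=\Gamma_\sigma\cK^+$, which equals $\cS^+_{t_0}$ by Lemma \ref{frame}. The statement about shift operators is (\ref{inter}). $\Box$

\section{Monodromy for symplectic resolutions}

\subsection{}
From now on $\pi:X\to X_0\subset V$ is a conical symplectic resolution. The torus $\bT$ contains the contracting action and scales the symplectic form by a character $\hbar^{-1}$. We fix a cocharacter $\lambda$ of $\ker\hbar$ and write $\mu=\mu(\lambda)$. Let $\Attr_\pm\subset X$ be the set of points $y$ for which $\lim_{x\to0}x^{\pm\lambda}y$ exists. It is the preimage of a linear subspace of $V$.

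In this section we assume that $X^\lambda$ is finite and that $X$ has a polarization,
$$TX=T^{1/2}+\hbar\,(T^{1/2})^*.$$
We take $\cP=T^{1/2}$. All matrices have rows and columns indexed by $X^\lambda=X^\bT$. Inequalities such as $v>0$ refer to the sign of $\pair v\lambda$.

\begin{Theorem}[{\cite[Theorem 1]{Ok21}}]\label{exist}
Outside a nowhere dense resonant locus, which is invariant under $\lambda(\C^\times)$, every fixed point $p'$ has a unique elliptic stable envelope for $\pm\lambda$. It is a holomorphic section of $\cS$, twisted by a line bundle from the base. It is supported on the full attracting set of $p'$, and its restriction to $p'$ is $\prod\theta(v)$ over the repelling tangent weights.
\end{Theorem}

Let $\Stab_\pm$ be the matrix whose column $p'$ consists of the restrictions of this section to the fixed points. Let $D_\pm$ be its diagonal part, and write $\Stab_\pm=D_\pm U_\pm$.

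\subsection{}
We study the shift equation along $\lambda$. Fix a generic point $t_*$ of the maximal compact subgroup of $\bT$, and restrict everything to the curve $t=t_*\lambda(a)$, $a\in\C^\times$.

The diagonal matrix $c_\pm=\e_\lambda(a)D_\pm(a/q)/D_\pm(a)$ does not depend on $a$. Indeed, $\theta(v)/\theta(\hbar/v)$ is multiplied by a constant under $a\mapsto qa$. The transformation law of the stable envelopes is
\begin{equation}\label{quasi}
\Stab_\pm(a)=\e_\lambda(a)\,\Stab_\pm(a/q)\,c_\pm^{-1},\qquad U_\pm(qa)=c_\pm U_\pm(a)\,c_\pm^{-1}.
\end{equation}
If the entry $(p,p')$ of $U_\pm$ is nonzero and $p\neq p'$, then a chain of orbit closures joins the two points. Computing the degrees of the ample bundles $L_i$ on this chain gives
\begin{equation}\label{pos}
\pm(\mu|_{p'}-\mu|_p)\in\Z_{\geq1}^r .
\end{equation}

\subsection{}
The $K$-theory of $X$ with support in $\Attr_-$ is free. A basis is given by the structure sheaves of the closures of the attracting cells. After rescaling by monomials, its restriction matrix $\bb_0$ is triangular with diagonal
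$$\Lambda=\prod_{v\in TX,\ v>0}(1-v).$$

\begin{Lemma}\label{basis}
There is a unique basis $\bb=\bb_0G$, with $G$ invertible over $\C[a^{\pm1}][[z]]$, such that the coefficients of
$$W=\Lambda^{-1}\J\,\bb$$
are regular at $a=0,\infty$, and $W|_{a=\infty}=1$.
\end{Lemma}
\begin{proof}
For a rational function $f$, let $[f]$ be the Laurent polynomial such that $f-[f]$ is regular at $0$ and vanishes at $\infty$. We must solve $[\Lambda^{-1}\J\bb_0G]=1$. At $z=0$ the matrix $\Lambda^{-1}\J\bb_0$ is unitriangular, so the left side is a unipotent linear operator applied to $G$. Hence there is a unique solution order by order in $z$, and its constant term is unitriangular.
\end{proof}

In the basis $\bb$, the equations (\ref{qde}) and (\ref{kahler}) are expressed through $W$ and explicit diagonal matrices. We now compute $W$. Since the tangent weights come in pairs $v,\hbar/v$, the diagonal matrices $\gamma_\pm=\Gamma\Lambda/D_\pm$ are
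$$\gamma_-=\prod_{v>0}\frac{\varphi(qv/\hbar)}{\varphi(qv)},\qquad 
\gamma_+=\prod_{v<0}\Big(-\frac\hbar v\Big)\frac{\varphi(v/\hbar)}{\varphi(v)} .$$
The first is holomorphic and invertible for $|a|\leq1$. The second is holomorphic and invertible for $|a|>1$, and meromorphic at $\infty$.

Let $\Sigma\subset\C^\times$ be the set of points where some tangent weight lies in $q^\Z$. It is a finite union of $q^\Z$-orbits. For $b\in\Sigma$ we have $|b|=|q|^w$, where $w$ is rational with bounded denominator. Fix a generic value $z_*$ of $z$, and put
$$N_b=1-(z/z_*)^{w\mu}\ \gamma_\pm^{-1}\,U_\pm(a,z_*)^{-1}\,\gamma_\pm\ (z/z_*)^{-w\mu},$$
with the sign $-$ for $w\geq0$ and $+$ for $w<0$. Define an operator on matrix functions by
$$(\mathcal Rf)(a)=\sum_{b\in\Sigma}\ \mathop{\mathrm{Res}}_{x=b}\frac{N_b(x)f(x)}{a-x}\,dx .$$
It is built from the elliptic stable envelopes and the tangent weights alone.

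\subsection{}
\begin{Theorem}\label{mon}
Let $X$ be a polarized conical symplectic resolution with $X^\lambda$ finite. In the basis $\bb$, the fundamental solution of quantum $K$-theory is
$$\boxed{\quad \J\,\bb=\Lambda\sum_{n\geq0}\mathcal R^n(1)\quad}$$
The series converges for small $z$ to a meromorphic function of $a\in\C^\times$. For generic small $z$, the matrices $\Phi_\pm=\Stab_\pm^{-1}\,\Gamma\,\J\,\bb$ have the following properties.

(i) $\Phi_-$ is holomorphic and invertible for $0<|a|\leq1$, and meromorphic at $0$. Similarly, $\Phi_+$ is holomorphic and invertible for $|a|>1$, and meromorphic at $\infty$.

(ii) In the basis $\bb$, equation (\ref{qde}) is rational in $a$ and has regular singularities. Its fundamental solutions at $0$ and $\infty$ are $\Phi_-^{-1}a^{\log_qc_-}$ and $\Phi_+^{-1}a^{\log_qc_+}$. Its monodromy is the elliptic $R$-matrix:
$$\Phi_+\Phi_-^{-1}=\Stab_+^{-1}\,\Stab_- .$$
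\end{Theorem}

\begin{proof}
\underline{Step 1: the poles of $W$.}
By Theorem \ref{main}, the coefficients of $\Gamma\Lambda W=\Psi\bb$ are holomorphic on $\C^\times$. So $W$ has poles only in $\Sigma$.

Let $b\in\Sigma$ and $t_0=t_*\lambda(b)$. Comparing absolute values shows that $\sigma=w\lambda$ is an exponent of $t_0$. With the sign chosen as above, we claim that the columns of $\Psi\bb$ lie in
\begin{equation}\label{latt}
\e_\sigma\cdot\big(H_\bT(Y,Y\setminus\Attr_\pm)\otimes\cO_{t_0}\big)\{z\}.
\end{equation}
For $w\neq0$ this is Theorem \ref{main}, since $Y^+=Y\cap\Attr_\pm$. For $w=0$ it follows from Lemma \ref{reg}, since $\bb$ is supported on $\Attr_-$ and $\Gamma$ is a characteristic class.

The cohomology group in (\ref{latt}) has a basis of closures of attracting cells of $Y$. Its restriction matrix is triangular, with the Euler classes of the repelling directions in $Y$ on the diagonal. These differ from the entries of $D_\pm$ by units. For any generic numerical $z$, the columns of $\e_\sigma^{-1}\Stab_\pm(a,z)$ lie in this group and hence form another basis of it.

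Since $\e_\sigma$ depends on $z$ only through $z^{w\mu}$, the module (\ref{latt}) is spanned by the columns of $(z/z_*)^{w\mu}\Stab_\pm(a,z_*)$. As $\gamma_\pm$ is invertible at $b$, we conclude that
\begin{equation}\label{loc}
(1-N_b)\,W\ \text{ is regular at }b.
\end{equation}

\underline{Step 2: the formula.}
Each coefficient of $W-1$ is rational, regular at $0$ and zero at $\infty$. It is therefore the sum of its principal parts at the points of $\Sigma$. By (\ref{loc}),
$$W=1+\mathcal RW.$$
Write $\mathcal R=\mathcal R_0+\mathcal R_1$, where $\mathcal R_0$ collects the points with $w=0$. The operator $\mathcal R_0$ is nilpotent, because the corresponding matrices $N_b$ are strictly triangular for the same order. By (\ref{pos}), every exponent of every $z_i$ in $N_b$ is at least $|w|$. So $\mathcal R_1$ raises the order in $z$, and $W=\sum\mathcal R^n(1)$.

Also, $\det(1-N_b)=1$. By (\ref{loc}), the coefficients of $\det W$ have no poles, and so $\det W=1$.

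\underline{Step 3: convergence.}
Choose $\rho>0$ so small that the discs $|a/b-1|\leq2\rho$, $b\in\Sigma$, are disjoint and miss a family of circles $|a|=R|q|^n$, $n\in\Z$. Let $\Omega\subset\C^\times$ be the complement of the closed discs of half this radius. For $0<\delta\leq1$, give series $f=\sum f_dz^d$ of holomorphic matrix functions on $\Omega$ the norm
$$\|f\|=\sum_d\delta^{d_1+\dots+d_r}\sup_\Omega|f_d| .$$

The summand of $\mathcal Rf$ labeled by $b$ is the negative part of the Laurent series of $N_bf$ on the annulus $\rho<|a/b-1|<2\rho$. Taking this part is a bounded operator, and by scaling the bound does not depend on $b$. By (\ref{quasi}) and the formulas for $\gamma_\pm$, the coefficients of $N_b$ grow at most exponentially in $|w|$ on these annuli. Hence the summand has operator norm at most $C^{1+|w|}\delta^{|w|}$, for a constant $C$.

Thus $\mathcal R_0$ is bounded and nilpotent, and $\|\mathcal R_1\|\to0$ as $\delta\to0$. It follows that $\|W\|<\infty$ for small $\delta$. Convergence inside the discs follows from the maximum principle applied to the coefficients of $\Gamma\Lambda W$.

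\underline{Step 4: the monodromy.}
Fix a generic small $z$. By Step 1, the columns of $\Stab_\pm(a,z)$ and those of $(z/z_*)^{w\mu}\Stab_\pm(a,z_*)$ span the same module of germs at $b$. So (\ref{loc}) says that $\Phi_\pm=U_\pm^{-1}\gamma_\pm W$ has no poles in the stated region. It is invertible there, because $\det\Phi_\pm=\det\gamma_\pm$.

On the circles $|a|=R|q|^n$ the matrix $W$ is bounded, and $U_\pm^{-1}$ grows at most polynomially. So $\Phi_-$ is meromorphic at $0$ and $\Phi_+$ is meromorphic at $\infty$. This proves (i).

By (\ref{inter}) and (\ref{quasi}), the matrix of $\mathsf A_\lambda$ in the basis $\bb$ is
$$\Phi_\pm(a/q)^{-1}\,c_\pm^{-1}\,\Phi_\pm(a),$$
for either sign. It is meromorphic on $\mathbb P^1$ and hence rational. The same formula shows that near $0$ and $\infty$ the equation is meromorphically equivalent to one with constant coefficients, and it gives the stated solutions. The last identity follows from the definition of $\Phi_\pm$.
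\end{proof}

\noindent{\bf Example:}
For the Hilbert scheme of points in $\C^2$, the matrices $\Stab_\pm$ are the sums over trees of \cite{Sm}, after inverting $z$ and rescaling rows and columns by monomials. Theorem \ref{mon} turns these sums into the fundamental solution for stable maps to the Hilbert scheme.

\section{Shift operators in cohomology: the product formula}

\subsection{}
Now let $X$ be any conical symplectic resolution, and let $\lambda$ be any cocharacter of $\ker\hbar$ acting nontrivially. We assume neither a polarization nor that $X^\lambda$ is finite.

We keep the notation of Section \ref{shiftsec} for the cohomological operators, in which $\widehat\cO$ is replaced by the virtual fundamental class. The variables $t,q$ become $\xi\in\mathrm{Lie}\,\bT$ and $\epsilon$, and the equivariant parameter on $X_\sigma$ is $\xi-\epsilon\sigma$. The denominators in $\J_\sigma$ and $\J'_\sigma$ become $-\epsilon/k-c_1(\LL_1)$ and $\epsilon/k-c_1(\LL_2)$. The proof of Proposition \ref{fact} gives
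\begin{equation}\label{cfact}
\Sh_{\sigma\tau}=\J'_\sigma\,\Delta_{\sigma\tau}\,\J_\tau,\qquad 
\Delta_{\sigma\tau}=z^{\mu(\tau-\sigma)}\prod_{v\in TX}\ \prod_{\pair v\sigma<m\leq\pair v\tau}(v-m\epsilon)^{-1},
\end{equation}
where $v$ now runs over the equivariant Chern roots. The operator $\Sh_{0\lambda}$ is the usual shift operator of Gromov--Witten theory \cite{OP,BMO,MO}.

\subsection{}
\begin{Definition}
A number $w\in\Q$ is a \emph{wall} if $w\pair\chi\lambda\in\Z$ for some weight $\chi$ of $V$ or of $TX|_{X^\bT}$ with $\pair\chi\lambda\neq0$.
\end{Definition}

If $w$ is not a wall, then $X_{w\lambda}=X^\lambda$. Indeed, every component of $X_{w\lambda}$ contains a $\bT$-fixed point, and the two tangent spaces agree there.

For any $w$ the variety $X_{w\lambda}$ is smooth and symplectic. Let
$$\Stab_{w,\pm}:H_\bT(X^\lambda)\to H_\bT(X_{w\lambda})$$
be its cohomological stable envelope for $\pm\lambda$, taken at the parameter $\xi-w\epsilon\lambda$. By \cite[Theorem 3.3.4]{MO} and its proof, this map is characterized by three conditions on the image of a class on a component $Z'$ of $X^\lambda$:

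($\star$) it is supported on the union of the attracting sets of the components $Z\leq Z'$;

($\star\star$) its restriction to $Z'$ is the given class times the Euler class of the repelling normal bundle;

($\star{\star}\star$) for $Z\neq Z'$, restriction to $Z$ raises the degree in the equivariant parameter of $\lambda$ by less than $\frac12\,\mathrm{codim}\,Z$.

\noindent
No signs are inserted in ($\star\star$).

\begin{Theorem}\label{prod}
Let $0=w_0<w_1<\dots<w_n=1$ be the walls in $[0,1]$. Then
$$\boxed{\quad \Sh_{0\lambda}=\prod_{j=0}^{n-1}\Stab_{w_j,+}\ z^{(w_{j+1}-w_j)\mu}\ \Stab_{w_{j+1},-}^{-1}\quad}$$
with $j$ increasing from left to right.
\end{Theorem}

Adjacent factors combine into the $R$-matrices $\Stab_{w,-}^{-1}\Stab_{w,+}$ of the varieties $X_{w\lambda}$. In particular, $\Sh_{0\lambda}$ is a Laurent polynomial in $z$.

\subsection{}
The theorem rests on the fact that a small rational shift \emph{is} the stable envelope.

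\begin{Proposition}\label{small}
Let $\sigma=w\lambda$ and $\tau=w'\lambda$, with $w,w'\in\Q$. If $w'=w$, then $\Sh_{\sigma\tau}=1$. If $w'\neq w$, and the closed interval between them contains no wall other than possibly $w$, then
$$\Sh_{\sigma\tau}=\Stab_{w,\pm}\ z^{(w'-w)\mu},$$
where $\pm$ is the sign of $w'-w$.
\end{Proposition}

\begin{proof}
Put $\eta=\mathrm{sign}(w'-w)\,\lambda$, so that $X_\tau=(X_\sigma)^\eta$. All attracting sets are taken in $X_\sigma$ with respect to $\eta$. For $\eta=0$ the stable envelope is the identity, so the two cases can be treated together.

\underline{Step 1: support.}
By the assumption on walls, the summands in (\ref{B}) have $m=\pair\chi\sigma$ and $\pair\chi\eta\geq0$. A section $s$ is thus determined by $s(0)$, and $s(\infty)=\lim_{x\to0}x^\eta s(0)$. Hence $\Sec_{\sigma\tau,d}$ maps properly to
$$\cL=\{(y,y')\in X_\sigma\times X_\tau:\ \lim_{x\to0}x^\eta\pi(y)=\pi(y')\},$$
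and $\cL$ is proper over $X_\sigma$. Let $c_d$ be the image of the virtual class in the equivariant Borel--Moore homology of $\cL$.

\underline{Step 2: dimension.}
Fix components $F\subset X_\sigma$ and $Z'\subset X_\tau$. The vertical tangent bundle of $X_{\sigma\tau}$ is symplectic. It therefore has degree zero, and its ages at the marked points are $\frac12\,\mathrm{codim}_XF$ and $\frac12\,\mathrm{codim}_XZ'$. By orbifold Riemann--Roch, the virtual dimension over $F\times Z'$ is $\frac12(\dim F+\dim Z')$.

The set $\cL\cap(F\times Z')$ is a disjoint union over the components $Z\subset F^\eta$. The piece of $Z$ is the preimage of $Z\times_VZ'$ under the affine bundle $\Attr(Z)\times Z'\to Z\times Z'$, which has rank
$$n_Z=\tfrac12(\dim F-\dim Z).$$
The Steinberg variety $X\times_{X_0}X$ of a symplectic resolution is isotropic \cite{Ka}, and $Z\times Z'$ is symplectic. Hence
\begin{equation}\label{dim}
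\dim Z\times_VZ'\leq\tfrac12(\dim Z+\dim Z').
\end{equation}
So the dimension of $\cL\cap(F\times Z')$ is at most the virtual dimension. It follows that $c_d$ is a linear combination of irreducible components of $\cL$ with coefficients in $\Q$.

\underline{Step 3: leading coefficients.}
Consider the refined restriction of $c_d$ to $Z\times Z'$. It is an equivariant class on $Z\times_VZ'$ of dimension $\frac12(\dim Z+\dim Z')-n_Z$. By (\ref{dim}), its degree in the parameter of $\eta$ is at most $n_Z$. The coefficient of degree $n_Z$ is a cycle $\ell_d(Z,Z')$ with rational coefficients.

We may therefore compute $\ell_d$ after restricting the equivariance to the subgroup
$$H=\{(\eta(a)q^\sigma,\,q)\}\subset\bT\times\C_q^\times.$$
The $H$-fixed maps are the sections $y=x^\sigma y_0$, $y_0\in X_\tau$, with $\eta$-fixed bubbles over $0$ and $\infty$. As in Proposition \ref{fact}, their virtual class is a refined pullback of the product of the virtual classes of the two bubble spaces.

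On a space of nonconstant bubbles, the symplectic form gives the cosection
$$H^1(C,f^*TX)\cong H^1(C,f^*\Omega_X)\to H^1(C,\omega_C)=\C$$
of the obstruction sheaf. It is surjective, being dual to $1\mapsto df$, and it is invariant under $\eta$. The virtual class of the $\eta$-fixed locus therefore vanishes \cite{KL}. Only the sections without bubbles contribute.

Their contribution is the diagonal of $X_\tau$ multiplied by $\Delta_{\sigma\tau}$. By the assumption on walls, $\Delta_{\sigma\tau}$ is $z^{(w'-w)\mu}$ times the Euler class of the repelling normal bundle of $X_\tau$ in $X_\sigma$. Thus $\ell_d(Z,Z')=0$ unless $Z=Z'$ and $d=(w'-w)\mu|_{Z'}$. In that case $\ell_d$ is the diagonal times the leading coefficient of this Euler class.

\underline{Step 4: the three conditions.}
Suppose that $c_d$ is nonzero over $Z'$. Let $Z$ be maximal among the components for which $\Attr(Z)\times Z'$ meets its support. By Step 2, near $Z\times Z'$ the cycle $c_d$ is the pullback to $\Attr(Z)\times Z'$ of a nonzero cycle $c'$ on $Z\times_VZ'$. Its restriction to $Z\times Z'$ is $c'$ times the repelling Euler class.

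By Step 3, we must have $Z=Z'$ and $d=(w'-w)\mu|_{Z'}$, and $c'$ is the diagonal. In this degree $c_d$ is indeed nonzero, again by Step 3. So exactly one degree occurs, and the corresponding operator satisfies ($\star$) and ($\star\star$). Condition ($\star{\star}\star$) is the vanishing of $\ell_d(Z,Z')$ for $Z\neq Z'$.
\end{proof}

\subsection{}
\noindent{\bf Proof of Theorem \ref{prod}:}
Write $\Sh_{w,w'}$ for $\Sh_{w\lambda,w'\lambda}$. By Proposition \ref{small} and (\ref{cfact}), $\J'_{w\lambda}=\J_{w\lambda}^{-1}$ for all $w$. Since $\Delta_{\rho\sigma}\Delta_{\sigma\tau}=\Delta_{\rho\tau}$, we obtain
$$\Sh_{w,w'}\,\Sh_{w',w''}=\Sh_{w,w''}.$$
Choose a rational $w'$ between $w_j$ and $w_{j+1}$. By Proposition \ref{small},
$$\Sh_{w_j,w_{j+1}}=\Sh_{w_j,w'}\,\Sh_{w_{j+1},w'}^{-1}=\Stab_{w_j,+}\ z^{(w_{j+1}-w_j)\mu}\ \Stab_{w_{j+1},-}^{-1}.$$
The product of these operators is $\Sh_{0\lambda}$. $\Box$

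\vspace{2mm}
\noindent{\bf Example:}
Let $X$ be the Hilbert scheme of $N$ points in $\C^2$, and let $\lambda$ act on $\C^2$ with weights $(1,-1)$. The walls are the fractions with denominator at most $N$. For a wall with denominator $k>1$, the variety $X_{w\lambda}$ is a disjoint union of Nakajima varieties of the cyclic quiver with $k$ vertices. In the conventions of \cite{Sm}, the value of $\mu$ at a partition is the sum of the contents of its boxes. Theorem \ref{prod} writes the shift operator of \cite{OP} for $(t_1,t_2)\mapsto(t_1-\epsilon,t_2+\epsilon)$ as a product of $R$-matrices over the Farey sequence of order $N$.

\end{document}
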